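\documentclass[a4paper,11pt,DIV=14,parskip=half-,abstract=true]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[colorlinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem{claim}{Claim}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calY}{\mathcal Y}
\newcommand{\calZ}{\mathcal Z}
\DeclareMathOperator{\Ric}{Ric}
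\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sk}{Sk}

\title{Mean Convex Surfaces and Trapped Regions\\ in Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the weak homotopy type of the space of mean convex domains in an arbitrary orientable Riemannian three-manifold, with no assumption on the curvature or on the genus. The space splits according to the largest region with minimal boundary that a domain contains. Each piece is weakly homotopy equivalent to the space of all domains obtained from a neighbourhood of this region by attaching handles of index $0$ and $1$. In particular, we count the path components of the space of mean convex Heegaard tori for every metric on a lens space; Buzano and Maillot did this for nonnegative Ricci curvature. We also show that, for generic metrics, relaxing $H>0$ to $H\ge0$ changes the homotopy type by attaching one edge for each minimal surface.
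\end{abstract}

\section{Introduction}

A basic question about a curvature inequality is how much topology it creates in the space of objects that satisfy it. For positive scalar curvature on a closed orientable three-manifold admitting such a metric, Marques~\cite{Mar} proved that the moduli space is path-connected, and Bamler--Kleiner~\cite{BK} proved that the space of these metrics is contractible.

The extrinsic counterpart is the moduli space $\calM_{H>0}(\Sigma,M)$ of unparametrised, embedded, two-sided copies of a closed connected surface $\Sigma$ in a Riemannian three-manifold $(M,g)$ that have $H>0$ for one choice of unit normal. For $M=\RR^3$, Buzano--Haslhofer--Hershkovits showed that this space is path-connected when $\Sigma$ is a sphere~\cite{BHH21} and that its components correspond to knot classes when $\Sigma$ is a torus~\cite{BHH19}. Buzano--Maillot~\cite{BM} then treated complete orientable manifolds with $\Ric_g\ge0$. They proved that $\calM_{H>0}(\Sph^2,M)$ is path-connected, and that the space $\calM_{H>0}(p,q)$ of mean convex Heegaard tori in the lens space $L(p,q)$ has
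\[
e(p,q):=\begin{cases}1&\text{if }q\equiv\pm1 \pmod p,\\ 2&\text{otherwise}\end{cases}
\]
path components. Under the stronger assumption $\Ric_g>0$, they also showed that the corresponding space $\calM_{H\ge0}(p,q)$ is path-connected.

These theorems concern path components, surfaces of genus at most one, and nonnegative Ricci curvature. In this article we remove all three restrictions. Dropping the curvature assumption changes the answer, because a mean convex surface can now enclose minimal surfaces, and it can never move across them. We show that this is the only obstruction, in every homotopy degree.

Throughout, $(M,g)$ is a connected orientable Riemannian three-manifold without boundary, not necessarily complete. A \emph{domain} is a smooth compact submanifold $K\neq M$ of codimension zero, possibly disconnected. We write $\calD$ for the space of \emph{mean convex} domains, those with $H=\operatorname{div}\nu>0$ for the outward normal $\nu$. Spaces of domains and surfaces carry the smooth topology. A one-sided minimal surface is called stable if its two-sided cover is. A metric is \emph{bumpy} if no closed immersed minimal surface has a nontrivial Jacobi field; this is a generic condition~\cite{Wh17}.

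A \emph{compression body} is a connected orientable manifold $W$ obtained from $F\times[0,1]$ by adding $0$-handles and then attaching $1$-handles away from $F\times\{0\}$. The closed surface $F$ may be empty or disconnected and may contain spheres. We put $\partial_-W=F\times\{0\}$ and $\partial_+W=\partial W\setminus\partial_-W$.

\begin{defi}
A \emph{minimal region} is a finite, possibly empty, disjoint union of closed embedded minimal surfaces and of domains with minimal boundary. For a minimal region $C$, let $\calH_C$ be the space of all domains $K$ with $C\subset\Int K$ such that, for a thin regular neighbourhood $N$ of $C$, every component of $K\setminus\Int N$ is a compression body $W$ with $\partial_+W\subset\partial K$ and $\partial_-W\subset\partial N$.
\end{defi}

No curvature condition is imposed on the elements of $\calH_C$. For example, $\calH_\emptyset$ is the space of all disjoint unions of handlebodies in $M$. Our main result is the following.

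\begin{theo}\label{theo.main}
Every $K\in\calD$ contains a largest minimal region $C(K)$, and $K\mapsto C(K)$ is locally constant. For every $C$ that occurs, the space $\calD_C=\{K\in\calD: C(K)=C\}$ is contained in $\calH_C$, and the inclusion $\calD_C\hookrightarrow\calH_C$ is a weak homotopy equivalence.
\end{theo}

Borrowing a term from general relativity (compare~\cite[Section~4]{HI}), we call the sets $C(K)$ the \emph{trapped regions} of $(M,g)$. The empty set is always one of them. For a bumpy metric they are exactly the minimal regions with stable boundary, and if $\Ric_g\ge0$ there is only the empty one; see Lemma~\ref{lemma.which}.

\begin{rem}
Theorem~\ref{theo.main} describes all components of $\calM_{H>0}(\Sigma,M)$ whose members bound a mean convex domain. These are all the components if $M$ is closed with $b_1(M)=0$, and they include all mean convex Heegaard surfaces in any closed $M$. In particular, if $\Ric_g\ge0$, the space of mean convex Heegaard surfaces of any genus is weakly equivalent to the space of all co-oriented Heegaard surfaces of that genus. The theorem does not cover nonseparating surfaces, nor surfaces whose mean convex side is noncompact.
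\end{rem}

For spheres we obtain a criterion that is exact for generic metrics.

\begin{theo}\label{theo.sphere}
Suppose that $M$ is complete with $\Ric_g\ge0$, or that $M$ is closed and contains no embedded stable minimal sphere or projective plane. Then $\calM_{H>0}(\Sph^2,M)$ is weakly homotopy equivalent to $M$. If $M$ is closed and bumpy and contains such a surface, then $\calM_{H>0}(\Sph^2,M)$ is disconnected.
\end{theo}

For Heegaard tori, the count of Buzano--Maillot becomes the case $a=1$, $b=0$ of a formula valid for all metrics. A \emph{Heegaard solid torus} is one side of a Heegaard torus.

\begin{theo}\label{theo.lens}
Let $g$ be any metric on $L(p,q)$, $p\ge0$. Let $a$ be the number of trapped regions that are disjoint unions of $n\ge0$ balls. Let $b$ be the number of those that are disjoint unions of one Heegaard solid torus and $n\ge0$ balls. Then $\calM_{H>0}(p,q)$ has exactly $e(p,q)\,a+b$ path components.
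\end{theo}

\begin{rem}
Each strictly stable minimal Heegaard torus contributes at least two to $b$. A connected sum with $m$ three-spheres along strictly stable necks gives $a\ge2^m$. The latter can be done with positive scalar curvature, so this weaker curvature condition gives no bound on the number of components.
\end{rem}

We now turn to $H\ge0$. Let $\calS$ be a union of isotopy classes of closed connected two-sided surfaces in $M$, separating or not. Let $\calS_{H>0}\subset\calS_{H\ge0}$ be the subspaces where the inequality holds for some choice of normal. Let $\calZ\subset\calS$ be the space of minimal surfaces, and let $\widetilde\calZ\to\calZ$ be the double cover given by the choice of a side.

\begin{theo}\label{theo.weak}
Assume that $\calZ$ is locally contractible and that its stable members are isolated in $\calZ$. Then $\calS_{H\ge0}$ is weakly homotopy equivalent to the double mapping cylinder of
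\[
\calZ\longleftarrow\widetilde\calZ\longrightarrow\calS_{H>0},
\]
where the second map pushes a minimal surface slightly to the chosen side. In particular, if $g$ is bumpy, then $\calS_{H\ge0}$ is weakly equivalent to $\calS_{H>0}$ with one edge attached for each minimal surface in $\calS$.
\end{theo}

\begin{rem}
The hypothesis also holds for real-analytic metrics with $\Ric_g>0$, since $\calZ$ is then locally an analytic set and has no stable members. We do not determine $\calS_{H\ge0}$ when the hypothesis fails. Note that, even for $\Ric_g>0$, the space $\calS_{H\ge0}$ depends on the metric. If $g$ is a bumpy metric with $\Ric_g>0$ on $\Sph^3$ that has $m$ embedded minimal spheres, then $\calM_{H\ge0}(\Sph^2,\Sph^3)$ is weakly equivalent to the wedge of $\Sph^3$ and $m$ circles. For the round metric it is weakly equivalent to $\RR\mathbb P^3$.
\end{rem}

Finally, the strict curvature inequality in the last result of~\cite{BM} quoted above is not needed.

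\begin{theo}\label{theo.nonneg}
For every $p\ge0$ and every metric on $L(p,q)$ with $\Ric_g\ge0$, the space $\calM_{H\ge0}(p,q)$ is path-connected.
\end{theo}

Here is a plan of the proofs. The papers~\cite{BHH21,BHH19,BM} rely on mean curvature flow with surgery. We work instead with functions whose level sets are mean convex, because these can be chosen in families.

In Section~\ref{sec.flow} we construct such functions on $K\setminus C(K)$. Mean convex Morse functions in the absence of minimal hypersurfaces are due to Gromov~\cite{Gr}. Our relative version combines a theorem of White~\cite{Wh00} with a duality argument of the kind used by Harvey--Lawson~\cite{HL09,HL13}.

In Section~\ref{sec.glue} we attach thin tubes along gradient lines. Mean convex handle attachment goes back to Lawson--Michelsohn~\cite{LM}, and versions with parameters appear in~\cite{BHH21,BM}. We need a version in which the tube meets the domain at an arbitrary angle and the result stays transverse to a given vector field.

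In Section~\ref{sec.skeleton} we use this to turn families of functions into families of mean convex domains. The main observation is that mean convex domains transverse to a fixed gradient field can be intersected, which makes the relevant space of them contractible. It is therefore enough to treat one function at a time, provided that the construction is stable under perturbation.

In Section~\ref{sec.functions} we show that the functions with critical points of index at most one on a compression body form a weakly contractible space. Cutting along discs reduces this to balls and products, where we use a conformal change to negative curvature. Section~\ref{sec.proofs} contains the proofs of the theorems above.

\section{Level set flow and trapped regions}\label{sec.flow}

A $C^2$ function $f$ is \emph{$2$-convex} if $\tr_P\nabla^2f>0$ for every tangent plane $P$; this is strict $2$-plurisubharmonicity in the sense of~\cite{HL13}. It is \emph{mean convex} if the inequality holds for all $P\subset\ker df$. At a regular point, the latter says that the sublevel set has $H>0$. On a compact set, mean convexity is equivalent to the existence of constants $\Lambda,c>0$ with
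\begin{equation}\label{eq.mc}
\tr_P\nabla^2f+\Lambda\,\bigl|df|_P\bigr|^2\ge c\qquad\text{for all }P,
\end{equation}
and then $e^{\Lambda f}$ is $2$-convex.

A compact set $Z$ is a \emph{barrier} if no locally defined mean convex function, restricted to $Z$, has a local maximum. It suffices to test $2$-convex functions. By the maximum principle, closed minimal surfaces and domains with $H\le0$ are barriers.

We use the following result on the level set flow. Since the flow stays inside $K$, we may replace $M$ by a closed manifold containing a neighbourhood of $K$.

\begin{theo}[White {\cite[Section 3 and Theorem 11.1]{Wh00}}]\label{thm.white}
Let $K_t$ be the level set flow of $K\in\calD$. Then $K_{t'}\subset\Int K_t$ for $t'>t$, and $K_\infty=\bigcap_tK_t$ is a minimal region. For large $t$ the boundaries $\partial K_t$ are smooth (possibly empty). They converge smoothly to $\partial K_\infty$, with two sheets over the components of $K_\infty$ that are surfaces and one sheet elsewhere.
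\end{theo}

\begin{lemma}\label{lemma.largest}
The set $C(K):=K_\infty$ contains every barrier in $K$. In particular, it is the largest minimal region in $K$. It is locally constant on $\calD$.
\end{lemma}

\begin{proof}
The level set flow contains every family of closed sets that starts in $K$ and avoids smooth compact flows. So let $Z$ be a barrier, and let $S_t$ be a smooth compact flow that is initially disjoint from $Z$. Where $d=\dist(\cdot,S_t)$ is small and positive, it is smooth and $|\partial_td-\Delta d|\le\Lambda d$. If $S_t$ reached $Z$, there would be a first time at which $e^{2\Lambda t}d$ takes a given small value at some $x\in Z$. There $\partial_td\le-2\Lambda d$, so $\Delta d<0$. Then $-d$ is mean convex near $x$ and has a maximum on $Z$ at $x$, a contradiction.

Enlarge $K$ to $K^+$ by a collar foliated by mean convex surfaces. Every barrier in $K^+$ lies in $K$. If $K'\in\calD$ is close to $K$, then $C(K)\subset K'\subset K^+$, and so $C(K')=C(K)$.
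\end{proof}

For large $t$ the surfaces $\partial K_t$ have $H>0$ by the strong maximum principle. Thus, for each trapped region $C$, we can fix a regular neighbourhood $N_0$ with $C(N_0)=C$ and a smooth mean convex function $\varrho:N_0\setminus C\to(-\infty,0]$ without critical points that tends to $-\infty$ at $C$. Namely, we take a constant minus the arrival time. The mean convex regular neighbourhoods $N_j=C\cup\{\varrho\le-j\}$ decrease to $C$. If $C=\emptyset$, they are empty.

\begin{lemma}\label{lemma.which}
Trapped regions have stable boundary, and every minimal region with strictly stable boundary is trapped. If $\Ric_g\ge0$, the only trapped region is the empty set.
\end{lemma}

\begin{proof}
Push a boundary component of a minimal region $C$ outwards along the first eigenfunction of the Jacobi operator $J=-\Delta-|A|^2-\Ric_g(\nu,\nu)$. If the component of $C$ is a surface, do this on both sides. The resulting mean curvature has the sign of the first eigenvalue, if this is nonzero. A negative eigenvalue thus gives a slightly larger barrier, so $C$ is not trapped. If all first eigenvalues are positive, we obtain a mean convex neighbourhood $K$ of $C$ with a mean convex foliation of $K\setminus C$, so $C(K)=C$.

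If $\Ric_g\ge0$, then $\partial_tH\ge\Delta H$ along $\partial K_t$ for large $t$. Hence $\min H$ cannot tend to zero, and $K_\infty$ is empty.
\end{proof}

\begin{defi}
A smooth function $f:W\to[0,1]$ on a compression body is \emph{admissible} if $f^{-1}(0)=\partial_-W$ and $f^{-1}(1)=\partial_+W$ are regular levels and
\begin{equation}\label{eq.index}
\text{at every critical point, the Hessian is positive definite on some plane.}
\end{equation}
The space of admissible functions is denoted by $\calF(W)$.
\end{defi}

Condition \eqref{eq.index} is open and does not involve the metric. It holds for $2$-convex functions. For Morse functions it says that all indices are at most one. Hence compression bodies are exactly the compact connected orientable cobordisms that carry such a function.

\begin{prop}\label{prop.functions}
Let $K_s$ be a compact family in $\calD_C$. For all large $j$ there is a continuous family of smooth $2$-convex functions $f_s:K_s\setminus\Int N_j\to[0,1]$ with regular levels $f_s^{-1}(0)=\partial N_j$ and $f_s^{-1}(1)=\partial K_s$. In particular, $\calD_C\subset\calH_C$.
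\end{prop}

\begin{proof}
The conditions on $f_s$ are convex, and a solution for one domain can be transported to all nearby domains. By a partition of unity it suffices to treat a single $K$. We may assume that $N_0\subset\Int K$.

For $j\ge1$ put $W_j=K\setminus\Int N_{j+1}$, and choose $\Lambda_j$ so that $\varrho_j=e^{\Lambda_j\varrho}$ is $2$-convex on $N_0\cap W_j$. Let $E_j$ be the vector space of smooth functions on $W_j$ that have the form $\alpha\varrho_j+\beta$ on $N_j\cap W_j$, with $\alpha,\beta\in\RR$.

\begin{claim}
Some $E_j$ contains a $2$-convex function.
\end{claim}

Suppose not. By the Hahn--Banach theorem there is, for each $j$, a probability measure $\mu_j$ on the bundle of tangent planes over $W_j$ with
\begin{equation}\label{eq.dual}
\int\tr_P\nabla^2u\;d\mu_j(P)=0\qquad\text{for all }u\in E_j .
\end{equation}
Let $Z_j\subset W_j$ be the projection of its support. Since $\varrho_j$ extends to an element of $E_j$, we have $Z_j\not\subset N_0$.

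No $2$-convex function $u$ has a local maximum on $Z_j$ at a point $x\notin N_j$. Indeed, subtracting $\dist(x,\cdot)^4$ makes such a maximum strict. Let $\theta$ be a smooth convex function that vanishes up to $u(x)-\eta$ and has $\theta'>0$ afterwards. Multiply $\theta\circ u$ by a cutoff function with small support that equals $1$ near $x$. For small $\eta$, the function $\theta\circ u$ vanishes near those points of $Z_j$ where the cutoff is not locally constant. The product lies in $E_j$ and makes the integral in \eqref{eq.dual} positive, which is impossible.

A subsequence of $Z_j\cup C$ converges in the Hausdorff metric to a compact set $Z\subset K$ with $C\subsetneq Z$. This set is a barrier. At points of $C$ this holds because $C$ is a barrier. At other points, a strict local maximum on $Z$ would produce local maxima on $Z_j$ outside $N_j$. This contradicts Lemma~\ref{lemma.largest} and proves the claim.

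Let $u\in E_j$ be $2$-convex, and subtract a constant so that $u<0$. On $N_j\cap W_j$ it is a function of $\varrho$ with positive derivative. Continue it to $N_{j+1}\setminus C$ as such a function, tending to $-\infty$ at $C$. By \eqref{eq.mc}, a thin collar of $\partial K$ carries a $2$-convex defining function $v\le0$. In this collar replace $u$ by a regularised maximum of $u$ and a large multiple of $v$; regularised maxima preserve $2$-convexity. The result is a mean convex function $f\le0$ on $K\setminus C$ with regular level $f^{-1}(0)=\partial K$. If $C\ne\emptyset$, then for all large $i$ its minimum on $K\setminus\Int N_i$ is attained exactly on $\partial N_i$. An affine function of $e^{\Lambda f}$, with $\Lambda$ large, has the required properties.
\end{proof}

\section{Mean convex gluing along gradient lines}\label{sec.glue}

In this section and the next, $W$ is a compression body with a metric $g$ for which $\partial_-W$ has $H>0$ with respect to the normal pointing into $W$. We consider $f\in\calF(W)$ with \emph{finitely many critical points} and put $X=\nabla f$. Orbits of $X$ are followed \emph{upwards} and those of $-X$ \emph{downwards}. Every half-orbit either reaches $\partial W$ or converges to a critical point.

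We use two standard facts. First, finiteness can be achieved for all members of a $k$-parameter family by a small perturbation supported in the interior. Indeed, by \eqref{eq.index} all critical points have corank at most one, and the jets of type $A_m$ or worse have codimension $m+2$. By Thom's transversality theorem a generic family avoids them when $m>k+1$.

Second, at a critical point $p$ that is not a nondegenerate minimum, the eigenvalues of $\nabla^2f$ satisfy $\lambda_1\le0<\lambda_2\le\lambda_3$. The centre-stable manifold theorem~\cite[Theorem~III.7]{Sh} then gives a $C^5$ curve through $p$ that is tangent to $X$, is tangent at $p$ to the first eigenspace, and contains the tail of every orbit converging upwards to $p$. We call it a \emph{central curve}. For a smooth family $(g_s,f_s)$, we can apply the same theorem to the system $\dot x=X_s(x)$, $\dot s=0$. This gives a central curve for $s_0$ that belongs to a $C^5$-continuous family of curves tangent to $X_s$, for $s$ near $s_0$.

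\begin{defi}
A \emph{block} is a set $L=\{\phi\le0\}$, where $\phi\in C^2(W)$ is negative on $\partial_-W$ and positive on $\partial_+W$, and where $\phi$ is mean convex with $X\phi>0$ along $\partial L:=\{\phi=0\}$. Continuous families of blocks are those given by $C^2$-continuous families of such \emph{defining functions}.
\end{defi}

Interiors of blocks are taken relative to $W$. Downward orbits cannot leave a block, and the set of critical points in a block is constant along paths of blocks.

\begin{lemma}[Intersections]\label{lemma.cap}
Let $\phi,\phi'$ range over a compact set of defining functions, with blocks $L,L'$. For all small $\eps>0$,
\[
\phi\vee\phi':=\eps\log\bigl(\tfrac12e^{\phi/\eps}+\tfrac12e^{\phi'/\eps}\bigr)
\]
defines a block, which lies in any prescribed neighbourhood of $L\cap L'$. We have $\phi\vee\phi=\phi$. On compact sets of pairs with $L\subset\Int L'$, the segment from $\phi$ to $\phi\vee\phi'$ consists of defining functions for small $\eps$.
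\end{lemma}

\begin{proof}
Write $\psi=\phi\vee\phi'$. On $\{\psi=0\}$ the weights $\theta=\frac12e^{\phi/\eps}$ and $\theta'=\frac12e^{\phi'/\eps}$ add up to one, and
\[
d\psi=\theta\,d\phi+\theta'd\phi',\qquad \nabla^2\psi=\theta\nabla^2\phi+\theta'\nabla^2\phi'+\eps^{-1}\theta\theta'(d\phi-d\phi')^2 .
\]
As $\eps\to0$, the weight $\theta$ tends to zero uniformly outside any neighbourhood of $\partial L$, and similarly for $\theta'$. Hence $X\psi>0$. On $P=\ker d\psi$, let $b$ be the norm of $d\phi-d\phi'$. Then $d\phi$ and $d\phi'$ have norms $\theta'b$ and $\theta b$ on $P$. Applying \eqref{eq.mc} near $\partial L$ and $\partial L'$ gives
\[
\tr_P\nabla^2\psi\ge c-o(1)+(\eps^{-1}-\Lambda)\theta\theta'b^2>0 .
\]
The remaining assertions hold because $\psi\to\max(\phi,\phi')$ uniformly, and $\psi\to\phi$ in $C^2$ near $\partial L$ when $L\subset\Int L'$.
\end{proof}

\begin{defi}
A \emph{string} is a compact embedded $C^5$ arc in $W\setminus\partial W$ that is tangent to $X$, has noncritical end points, and is such that $\nabla^2f$ is positive definite on its normal plane at each critical point on it. An end is \emph{upper} if $X$ points out of the arc there, and \emph{lower} otherwise. A finite disjoint union $\Gamma$ of strings is \emph{attached} to a block $L$ if its lower ends lie in $\Int L$, while its upper ends and its critical points lie outside $L$.
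\end{defi}

In that case $\Gamma\cap L$ consists of one arc at each lower end, and $\Gamma$ crosses $\partial L$ transversally. Short pieces of central curves are strings.

\begin{theo}[Gluing]\label{thm.glue}
Let $\Gamma$ be attached to $L$. There is a path of blocks $\calG_\lambda(L,\Gamma)$, $0<\lambda\le\lambda_0$, with the following properties.
\begin{enumerate}
\item For small $\lambda$, the interior of $\calG_\lambda(L,\Gamma)$ contains $\Gamma$ and any given compact subset of $\Int L$.
\item For small $\lambda$, any given neighbourhood of $L\cup\Gamma$ contains $\calG_\lambda(L,\Gamma)$.
\end{enumerate}
If $(g,f,L,\Gamma)$ varies in a compact continuous family, then $\lambda_0$ can be chosen uniformly and $\calG_\lambda$ continuously.
\end{theo}

The junction between the tube and $L$ is modelled on a Euclidean region. We write $x=(y,\zeta)\in\RR^2\times\RR$ and $e=(0,1)$.

\begin{lemma}\label{lemma.model}
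For each unit vector $n$ with $\langle n,e\rangle>0$ there is a smooth closed region $\Omega\subset\RR^3$, with outward normal $\nu$ and with the $\zeta$-axis in its interior, such that:
\begin{enumerate}
\item $H>0$ on $\partial\Omega$.
\item Outside a compact set, $\partial\Omega$ consists of a half-cylinder $\{|y|=1,\ \zeta\ge\zeta_0\}$ and a graph $\{\xi+(a-\kappa\log|\xi|)\,n:\xi\perp n\}$, with $\Omega$ inside the former and below the latter.
\item For some $c>0$, at each point either $\langle\nu,e\rangle\ge c$, or $\nu$ is a combination of $e$ and $y/|y|$ with nonnegative coefficients.
\end{enumerate}
On compact sets of vectors $n$, the region can be chosen to depend continuously on $n$, with uniform constants.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm.glue} (assuming Lemma \ref{lemma.model})]
Prolong $\Gamma$ slightly along the flow. Let $(y',z)$ be Fermi coordinates about it, with foot point $\gamma(z)$, and let $r=|y'|$. As $\nabla f$ is tangent to $\Gamma$,
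\begin{equation}\label{eq.Xr}
Xr=r\,\nabla^2f(e_r,e_r)+O(r^2),\qquad e_r=\nabla r .
\end{equation}
Put $y=e^{\Lambda f(\gamma(z))}y'$. Then $X\log|y|=\Lambda|X|^2+\nabla^2f(e_r,e_r)+O(r)$. By the definition of a string, we can fix $\Lambda$ so large that this is positive near $\Gamma$.

We first construct the tube. Along $\Gamma$ the Hessian of $|y|^2$ is nonnegative of rank two, so $|y|^2$ is $2$-convex near $\Gamma$. For small $\lambda$, the tube $\{|y|\le\lambda\}$ is therefore mean convex, and $X$ points out of it. At an upper end $z_0$, with $z$ oriented outwards, we close it by the cap
\[
|y|^2-\lambda^2w\bigl((z-z_0)/\lambda\bigr)\le0,
\]
where $w$ is smooth and concave, $w=1$ on $(-\infty,0]$ and $w(1)=0$. The Hessian of the new term is at least $-O(\lambda)$, and $Xz>0$. So both properties persist on the cap.

Next let $q\in\Gamma\cap\partial L$, with $z(q)=0$ and $Xz>0$. Near $q$ we have $L=\{z\le b(y)\}$. Put $\zeta=e^{\Lambda f(q)}\bigl(z-b(y)+db_0(y)\bigr)$. In the $C^2$ coordinates $x=(y,\zeta)$, the string is the $\zeta$-axis and $L$ is a half-space $\{\langle x,n\rangle\le0\}$ with $\langle n,e\rangle>0$. At the origin, $g$ is a multiple of the Euclidean metric and $X$ is a positive multiple of $e$. A surface with Euclidean normal $\nu$, second fundamental form $A$ and mean curvature $H_0$ has
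\begin{equation}\label{eq.compare}
H_g=c_0H_0+O(|x|\,|A|)+\Theta(x,\nu).
\end{equation}
Here $c_0>0$, and the continuous function $\Theta$ collects the Christoffel terms. Applying this to $\partial L$ gives $\Theta(0,n)>0$.

Fix a small $\delta>0$. Near $q$, replace the union of $L$ and the tube by $\lambda\Omega$. In the range $\delta\le|\xi|\le2\delta$, multiply the graph function $\lambda\bigl(a-\kappa\log(|\xi|/\lambda)\bigr)$ by a fixed cutoff, so that the graph joins $\partial L$. In this range the surface converges to $\partial L$ in $C^2$ as $\lambda\to0$, so it is mean convex and transverse to $X$. The half-cylinder is part of the tube.

On the graph over $R\lambda\le|\xi|\le\delta$ we have $H_0>0$ and $|\nu-n|+|x||A|=O(1/R)$. Hence $H_g>0$ by \eqref{eq.compare}, once $\delta$ and $1/R$ are small. What remains is a fixed compact part of $\partial\Omega$ scaled by $\lambda$. There $H_0\ge c_R/\lambda$ with $c_R>0$, while the other terms of \eqref{eq.compare} are bounded, so $H_g>0$ for small $\lambda$.

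Finally, $X$ points outwards on the inserted piece by property 3 of the model. In the first alternative this holds because $X$ is close to $X(0)$ for small $\delta$. In the second it holds because $X\zeta>0$ and $X|y|>0$. The two listed properties are clear from the construction. It does not depend on a choice of normal frame, and all constants are uniform over compact families.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma.model}]
Choose $\vartheta_0>0$ with $\angle(n,e)+2\vartheta_0<\pi/2$. A surface of revolution $\zeta=v(r)$, with $r=|y|$ and $v'=-\tan\vartheta$, has $H=r^{-1}(r\sin\vartheta)'$. Leave the unit cylinder smoothly downwards, bending outwards so slightly that $H$ stays positive. Then let $\vartheta$ decrease to $\vartheta_0$, so slowly that $(r\sin\vartheta)'>0$. Keep $\vartheta=\vartheta_0$ on a long interval. Afterwards pass, again with $\vartheta'\le0<(r\sin\vartheta)'$, to $\tan\vartheta=\kappa/r$, which satisfies the same inequalities. Translate vertically so that the conical part has its vertex at the origin. This settles the case $n=e$.

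Let $R_t$, $0\le t\le1$, be the rotations that turn $e$ to $n$ along the shortest arc. Apply the diffeomorphism $\Phi(x)=R_{\beta(\log|x|)}\,x$ to the conical part and everything beyond it, but not to the cylinder. Here $\beta$ increases from $0$ to $1$ far out within the conical part. If that part is long enough, $\beta'$ and $\beta''$ are as small as we like. On each dyadic shell, rescaled to unit size, $\Phi$ is then $C^2$-close to a rotation. So $H>0$ is preserved, and the new normals make an angle of at most $\angle(n,e)+2\vartheta_0$ with $e$. Each moved point lies within angle $\vartheta_0$ of one of the planes $(R_te)^\perp$. The moved part therefore misses the $\zeta$-axis and the half-cylinder, and the surface is embedded.
\end{proof}

When $f$ itself is $2$-convex, we can also produce a thin tube by lowering $f$ along a string.

\begin{lemma}[Lowering]\label{lemma.lower}
Let $f$ be $2$-convex, let $\Gamma$ be a string and let $\delta>0$. For all small $\eta>0$ there is a smooth nondecreasing function $\chi$ on $[0,\eta]$, equal to $-2\delta$ near $0$ and to $0$ near $\eta$, with the following property. On the normal tube $\{r\le\eta\}$ about $\Gamma$, the function $u=f+\chi(r)$ is mean convex, and $Xu>0$ wherever $X\ne0$.
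\end{lemma}

\begin{proof}
Let $\tr_P\nabla^2f\ge c>0$ and write $h=\chi'$. If the unit normal of $P$ has radial and angular components $n_r$ and $n_\theta$, then
\begin{equation}\label{eq.trace}
\tr_P\nabla^2\chi=h'(1-n_r^2)+\frac hr(1-n_\theta^2)+O(h).
\end{equation}
We choose successively small constants $\eps$, then $r_0<\eta/2$, then $\lambda\le\eps r_0$, and put
\[
h(r)=\alpha(r/r_1)\,\beta(r)\,(\eps+\lambda/r).
\]
Here $\beta$ is a cutoff equal to $1$ on $[0,\eta/2]$ and to $0$ near $\eta$. The function $\alpha$ is nondecreasing, vanishes near $0$, equals $1$ on $[1,\infty)$, and is convex where $\alpha\le\frac12$. As $r_1$ decreases from $\lambda/\eps$ to $0$, the integral of $h$ increases from $O(\eps)$ to $\infty$. We fix $r_1$ so that it equals $2\delta$. Then $rh\le2\eps\eta$, and at every $r$ one of the following holds:
\[
\text{(i)}\quad h\le2\eps,\quad h'\ge-c/2;\qquad\qquad\text{(ii)}\quad r\le r_0,\quad h\ge\eps,\quad (rh)'\ge0 .
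\]
In case (i), the expression \eqref{eq.trace} exceeds $-c$ if $\eps$ is small. In case (ii), let $P$ be orthogonal to $\nabla u=\nabla f+he_r$. The radial and angular components of $\nabla f$ are $O(r)$. So for small $r_0$ we have $n_r^2-n_\theta^2\ge c_1\eps^2$ with a fixed $c_1>0$, and \eqref{eq.trace} is at least $h\,(c_1\eps^2/r-O(1))>0$. Thus $u$ is mean convex.

Lastly, $Xu=|X|^2+h\,Xr$. By \eqref{eq.Xr}, the second term is nonnegative near the critical points on $\Gamma$, and it is $O(\eps)$ everywhere.
\end{proof}

\section{Reduction to a neighbourhood of the skeleton}\label{sec.skeleton}

The \emph{skeleton} $\Sk(Z)$ of a set $Z\subset W$ is the union of $\partial_-W$ and all points whose upward orbit converges to a critical point in $Z$. Apart from $\partial_-W$, it consists of finitely many orbits. The skeleton of a block is a compact subset of its interior and is constant along paths of blocks.

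For compact sets we write $Z\succ Z'$ if, for every neighbourhood $U$ of $Z'$, there is a path of blocks $L_t$ with $Z\subset\Int L_0$ and $L_1\subset U$.

\begin{defi}
A block $L$ is \emph{shrinkable} if $L\succ\Sk(L)$. It is \emph{full} if it contains all critical points of $f$.
\end{defi}

The goal of this section is the following theorem.

\begin{theo}\label{thm.family}
Let $(g_s,f_s)$, $s\in D^k$, $k\ge0$, be a smooth family of data as in Section~\ref{sec.glue}, and assume that $f_s$ is $2$-convex for $s\in\partial D^k$. For small $\eta>0$ there is a family of smooth, full, shrinkable blocks $L_s$ for $(g_s,f_s)$, continuous in the smooth topology, with $L_s=\{f_s\le1-\eta\}$ for $s\in\partial D^k$.
\end{theo}

We begin with a consequence of Lemma~\ref{lemma.cap}. Let $L$ be a block and $L_t$ a path of blocks with $L\subset\Int L_0$, with defining functions $\phi$ and $\phi_t$. The segment from $\phi$ to $\phi\vee\phi_0$, followed by the path $\phi\vee\phi_t$, joins $L$ to a block in any prescribed neighbourhood of $L_1$. This path stays in any prescribed neighbourhood of $L$.

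It follows that $\succ$ is transitive. It also follows that a shrinkable block can itself be deformed into any neighbourhood of its skeleton, without leaving a given neighbourhood of the block. Since every block can be slightly enlarged through blocks, shrinkability is preserved along paths.

\begin{lemma}\label{lemma.attach}
Let $L$ be a shrinkable block.
\begin{enumerate}
\item Let $B$ be a small convex component of a sublevel set of $f$ around a nondegenerate minimum, disjoint from $L$. Then $L\cup B$ is shrinkable.
\item If $\Gamma$ is attached to $L$, then $L\cup\Gamma\succ\Sk(L\cup\Gamma)$, and all the blocks $\calG_\lambda(L,\Gamma)$ are shrinkable.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first point, shrink $L$ in the complement of $B$, and shrink $B$ through sublevel sets.

For the second, let $U$ be an open neighbourhood of $\Sk(L\cup\Gamma)$. Choose a path $L_t$ with $L\subset\Int L_0$ and $L_1\subset U$ that avoids the upper ends and the critical points of $\Gamma$. We deform the pair $(L_0,\Gamma)$ through attached pairs in three stages.

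First prolong the lower ends downwards until they lie in $\bigcap_t\Int L_t$. This is possible because their orbits approach $\partial_-W$ or a critical point in $L$. The strings remain embedded and disjoint, since a downward orbit in $\Int L$ never returns to $\partial L$. Next run the path $L_t$. Finally retract each upper end along its string until it is close to the nearest critical point on that string, or close to $\partial L_1$ if there is none.

Every point of a string that is not on the orbit of an upper end flows upwards to a critical point on the string. Hence the final pair lies in $U$. Applying Theorem~\ref{thm.glue} to this path of pairs, with $\lambda$ small, gives $L\cup\Gamma\succ\Sk(L\cup\Gamma)$. Letting $\lambda\to0$ shows that $\calG_\lambda(L,\Gamma)\succ L\cup\Gamma$, and that these two sets contain the same critical points. Transitivity finishes the proof.
\end{proof}

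\begin{prop}\label{prop.sublevel}
If $f$ is $2$-convex, then $\{f\le t\}$ is a shrinkable block for every regular value $t\in(0,1)$.
\end{prop}

\begin{proof}
For small $t$ the set is a collar of $\partial_-W$ or is empty, so we only have to pass a critical value $c$. Let $\Gamma$ consist of short central curves through those critical points of value $c$ that are not nondegenerate minima. Choose $\delta$ so small that $c$ is the only critical value in $[c-4\delta,c+4\delta]\subset(0,1)$, and that $|f-c|>4\delta$ at the ends of $\Gamma$. Let $B$ be the union of the small convex components of $\{f\le c+\delta\}$ around the nondegenerate minima of value $c$. By induction and Lemma~\ref{lemma.attach}, the block $L=\{f\le c-\delta\}\cup B$ is shrinkable, and $\Gamma$ is attached to it.

Define $u$ by Lemma~\ref{lemma.lower} in thin tubes about $\Gamma$, and put $u=f$ elsewhere. The sets $\{u\le t\}\cup B$ with $|t-c|\le\delta$ form a path of blocks. Indeed, the critical points on $\Gamma$ now have value $c-2\delta$. The jump of $u$ across the end discs of the tubes is irrelevant, since $|f-c|>3\delta$ there. For $t=c+\delta$ the block contains $\{f\le c+\delta\}$, and for $t=c-\delta$ it lies in the union of $L$ and the tubes. As the tubes are arbitrarily thin,
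\[
\{f\le c+\delta\}\succ L\cup\Gamma\succ\Sk(L\cup\Gamma)=\Sk(\{f\le c+\delta\}).\qedhere
\]
\end{proof}

For a family as in Theorem~\ref{thm.family}, let $\calT_s\subset C^2(W)$ be the set of defining functions of full shrinkable blocks for $(g_s,f_s)$.

\begin{prop}\label{prop.fibres}
Each $\calT_s$ is nonempty and weakly contractible, and $\calT=\{(s,\phi):\phi\in\calT_s\}$ is open in $D^k\times C^2(W)$.
\end{prop}

\begin{proof}
Fix $s_0$, and order the critical points $p_1,\dots,p_m$ of $f_{s_0}$ by increasing value. We construct inductively a set $L^j$ that contains $p_1,\dots,p_j$ and no other $p_i$, and that is a shrinkable block \emph{for all $s$ near $s_0$}. For $L^0$ we take a thin collar of $\partial_-W$, which shrinks through parallel surfaces.

If $p_j$ is a nondegenerate minimum, it persists for $s$ near $s_0$. We add to $L^{j-1}$ a small component of a sublevel set of $f_s$ around it, depending continuously on $s$. Otherwise, take a short central curve through $p_j$ and prolong its lower ends downwards until they enter $\Int L^{j-1}$. They do so because $L^{j-1}$ contains $\partial_-W$ and all critical points of smaller value. This string belongs to a continuous family of strings $\Gamma_s$ for $(g_s,f_s)$, attached to $L^{j-1}$. We form $\calG_\lambda(L^{j-1},\Gamma_s)$ with $\lambda$ independent of $s$.

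In both cases Lemma~\ref{lemma.attach} gives a continuous family of shrinkable blocks. Let $L^j$ be its member at $s_0$. For $s$ near $s_0$, linear interpolation of defining functions joins $L^j$ to the member at $s$ through blocks for $(g_s,f_s)$. Thus $L^j$ is shrinkable for these $s$. At the end, $L^m$ is full and shrinkable for all $s$ near $s_0$. In particular, $\calT_{s_0}\ne\emptyset$.

Now let $\phi_a$, $a\in\Sph^n$, be a family in $\calT_{s_0}$, and fix $b\in\Sph^n$. All these blocks have the same skeleton. So there is a path $\psi_t$ from $\phi_b$ to a function $\psi_1$ whose block lies in the interior of all of them. By Lemma~\ref{lemma.cap}, the family $a\mapsto\phi_a\vee\phi_b$ is homotopic to $a\mapsto\phi_a\vee\psi_1$, and hence to the constant $\psi_1$. For $n=0$, applying this with both choices of $b$ joins both functions of the family to their common product under $\vee$. For $n\ge1$, the map
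\[
\Sph^n\times\Sph^n\to\calT_{s_0},\qquad(a,b)\mapsto\phi_a\vee\phi_b,
\]
is null-homotopic on both factors, hence on the diagonal. On the diagonal it is the given family. So $\calT_{s_0}$ is weakly contractible.

Finally, any $\phi\in\calT_{s_0}$ is joined to a defining function of $L^m$ by a path. For $s$ near $s_0$, this path and a small ball around $\phi$ consist of defining functions for $(g_s,f_s)$. They therefore lie in $\calT_s$, which proves openness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.family}]
Since $\calT$ is open in a product, the projection $\calT\to D^k$ is a Serre microfibration. A Serre microfibration with weakly contractible fibres is a Serre fibration~\cite[Lemma~2.2]{We}, so every section over $\partial D^k$ extends over $D^k$. By Proposition~\ref{prop.sublevel}, $s\mapsto f_s-1+\eta$ is such a section. Using openness and a partition of unity on $D^k$, we approximate the extension by a family of smooth functions without changing it over $\partial D^k$.
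\end{proof}

\section{Reduction to balls and products}\label{sec.functions}

No metric is given in this section. We prove the following result.

\begin{theo}\label{thm.functions}
For every compression body $W$, the space $\calF(W)$ is weakly contractible.
\end{theo}

The deep input is that $\Diff(F\times[0,1]\text{ rel }F\times\{0\})$ is contractible when $F$ is a circle~\cite{Sm} or a closed orientable surface~\cite{Ha76,Iv,Ha83}. By Cerf's correspondence between pseudo-isotopies and functions~\cite{Ce}, the following spaces are then weakly contractible:
\begin{enumerate}
\item[(a)] the functions in $\calF(F\times[0,1])$ without critical points;
\item[(b)] the functions in $\calF(\bar B^3)$ whose only critical point is a nondegenerate minimum;
\item[(c)] the space $\calB$ of functions $D^2\to(0,1]$ with regular level $\partial D^2$ of value $1$ whose only critical point is a nondegenerate minimum.
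\end{enumerate}

We first record two ways of adjusting functions near the boundary. Let $r\ge0$ be a collar coordinate at $\partial W$. Let $\calF'(W)$ be the space of smooth functions $W\to\RR$ satisfying \eqref{eq.index} such that $\pm df$ is nowhere a nonnegative multiple of $dr$ along $\partial_\pm W$.

\begin{lemma}\label{lemma.collar}
\begin{enumerate}
\item The inclusion $\calF(W)\subset\calF'(W)$ is a weak equivalence. The deformations that prove this leave the functions unchanged near their critical points and create no new ones.
\item Given $f_*\in\calF(W)$, every compact family in $\calF(W)$ can be deformed, within an arbitrarily thin collar, so that its members agree with $f_*$ near $\partial_+W$, or near $\partial_-W$. A member is not changed at points where it already equals $f_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a compact family in $\calF'(W)$, the boundary condition holds on a whole collar. Let $\beta(r)$ be a nonincreasing cutoff supported there, with $\beta'(0)<0$. Adding $\pm t\beta(r)$ near $\partial_\pm W$, with $t\ge0$, creates no critical points. For large $t$ it gives $\pm\partial_rf<0$ on a smaller collar. Now interpolate linearly to $(1-\beta_1)f\pm\beta_1(\Lambda-r)$. Here $\beta_1$ is a nonincreasing cutoff supported in the smaller collar and equal to $1$ near $0$, and $\Lambda$ is large. The sign of $\partial_rf$ is preserved. At the end, $\partial_+W$ is the set of maximum points and $\partial_-W$, if nonempty, is the set of minimum points. Functions that had this property initially keep it throughout. Composing with increasing affine maps proves the first point.

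For the second, use $f+t\beta(r)(f_*-f)$, $0\le t\le1$, with a logarithmic cutoff $\beta$ for which $|r\beta'|$ is small. Since $f_*-f=O(r)$, the derivative in $r$ keeps its sign.
\end{proof}

The next lemma lets us cancel critical points in families. Conformal changes of this type are a familiar source of negative curvature on manifolds with boundary; see for instance~\cite{Yu} for functions without critical points.

\begin{lemma}\label{lemma.negative}
Let $f_a$ be a compact family of smooth functions satisfying \eqref{eq.index} on a compact three-manifold. There are $\Lambda>0$ and a continuous family of metrics $g_a$ of negative sectional curvature for which $u_a=e^{\Lambda f_a}$ is $2$-convex. Finitely many common regular level surfaces of the $f_a$ can be made strictly convex with respect to the normal $\nabla f_a$.
\end{lemma}

\begin{proof}
A symmetric form $Q$ has positive $g$-trace on every plane if and only if
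\[
g(v,v)Q(w,w)+g(w,w)Q(v,v)-2g(v,w)Q(v,w)>0
\]
for all independent $v,w$. This condition is convex in $g$. If $Q$ is positive definite on a plane, it can be met by making the $Q$-orthogonal line perpendicular to that plane and very long. A partition of unity therefore gives metrics $h_a$ for which $f_a$ is $2$-convex at its critical points. For large $\Lambda$, we then have $\tr_P\nabla^2u_a>0$ for every plane $P$ containing $\nabla u_a$. By compactness,
\[
\tr_P\nabla^2u_a+\mu|\nabla^\perp u_a|^2\ge c>0
\]
for all planes $P$ and all large $\mu$, where $\nabla^\perp$ is the component normal to $P$. For $g_a=e^{2\mu u_a}h_a$, the sectional curvature of $P$ and the trace over $P$ of the Hessian of $u_a$ are $e^{-2\mu u_a}$ times
\[
\sec_{h_a}(P)-\mu\bigl(\tr_P\nabla^2u_a+\mu|\nabla^\perp u_a|^2\bigr)\qquad\text{and}\qquad\tr_P\nabla^2u_a+2\mu|\nabla^\perp u_a|^2,
\]
respectively. On $\ker du_a$ the new Hessian is $\nabla^2u_a+\mu|\nabla u_a|^2h_a$. So every large $\mu$ works.
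\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.functions}]
Let $f_a$, $a\in\Sph^k$, $k\ge0$, be a family in $\calF(W)$. By Lemma~\ref{lemma.collar} it suffices to contract it in $\calF'(W)$. We distinguish three cases.

\begin{case}
$W$ is a product or a ball.
\end{case}

Let $W$ be a product. We may assume that all $f_a$ agree near $\partial_-W$. Glue a handlebody $V$ to $\partial_-W$, and extend all $f_a$ over $V$ by one Morse function with indices at most one. Lemma~\ref{lemma.negative} gives negatively curved metrics $g_a$ on $\widehat W=V\cup W$ for which $V$ and $\widehat W$ have strictly convex boundary.

Follow the outward normal geodesic from $x\in\partial V$ up to the time $T(x)\in(0,\infty]$ at which it hits $\partial\widehat W$. It does so transversally, by strict convexity, so $T$ is continuous. By the curvature and convexity conditions there are no focal points, and the equidistant surfaces are locally strictly convex. The normal exponential map therefore extends the identity of $V$ to a local diffeomorphism
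\[
V\cup\{(x,t)\in\partial V\times[0,\infty):t\le T(x)\}\longrightarrow\widehat W
\]
taking boundary to boundary. The pulled-back metric is complete, since $t$ is proper and $1$-Lipschitz. So this map is a covering. As $\pi_1(V)\to\pi_1(\widehat W)$ is onto, it is a diffeomorphism.

Hence $d_a=\dist_{g_a}(V,\cdot)$ is smooth and $2$-convex on $W$ and has no critical points. Its normal derivatives on $\partial W$ have the same signs as those of $u_a$. Thus $f_a$ is homotopic in $\calF'(W)$ to $u_a$, and then linearly to $d_a$. The family $d_a$ is null-homotopic by Lemma~\ref{lemma.collar} and (a). If $W$ is a ball, the same argument applies to the squared distance from a fixed interior point, and we use (b).

\begin{case}
$W$ is neither a product nor a ball, and $\partial_-W$ contains no sphere.
\end{case}

We argue by induction on the genus of $\partial_+W$. A smooth properly embedded disc is \emph{essential} if its boundary lies in $\partial_+W$ and is not null-homotopic there. Such discs exist in the present case. Let $\calK$ be the simplicial complex whose vertices are the essential discs themselves, not their isotopy classes, and whose simplices are finite sets of pairwise disjoint discs. A disc $D$ is \emph{adapted} to $f\in\calF(W)$ if $f|_D\in\calB$; this is an open condition on $f$. For a simplex $\sigma$, let $\calF_\sigma\subset\calF(W)$ consist of the functions to which all discs of $\sigma$ are adapted.

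The first claim is a variant of the standard surgery argument; compare~\cite{McC,BBS}.

\begin{claim}\label{claim.K}
$\calK$ is weakly contractible.
\end{claim}

Consider a simplicial map from a sphere to $\calK$, involving discs $D_1,\dots,D_m$. Its homotopy class does not change if $D_i$ is replaced by an essential disc that is disjoint from $D_i$ and from every $D_j$ disjoint from $D_i$. Fix an essential disc $D_0$ and a point $x_0\in\partial D_0$. Passing to parallel copies, we make all $D_i$ and their boundaries transverse to $D_0$ and disjoint from $x_0$.

Each component of each $D_i\cap D_0$ cuts off a subdisc of $D_0$ that misses $x_0$. Let $\Delta$ be one of least area, cut off by $D_i$. Its interior misses $D_i$, and $\Delta$ misses every $D_j$ disjoint from $D_i$. Surgery of $D_i$ along $\Delta$ gives a disc and a sphere, or two discs, and in both cases one of the resulting discs is essential. Pushed off $D_i$, it is an allowed replacement, and it meets $D_0$ in fewer components. After finitely many steps all discs miss $D_0$, so the map lands in the star of $D_0$. This proves the claim.

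\begin{claim}\label{claim.sigma}
Each $\calF_\sigma$ is nonempty and weakly contractible.
\end{claim}

Cutting $W$ along $\sigma$ gives compression bodies~\cite[Section~3.1]{SSS}. They have smaller genus and no spheres in their negative boundaries. So $W$ is obtained from them by attaching $1$-handles with co-cores $\sigma$, and a corresponding Morse function lies in $\calF_\sigma$.

Let $h_a$ be a family in $\calF_\sigma$ parametrised by a sphere. Around each disc choose a product neighbourhood $D^2\times[-2,2]$, with coordinates $(y,z)$, so thin that all $h_a(\cdot,z)$ lie in $\calB$. Every smooth function with this property satisfies \eqref{eq.index} there. By (c), we can therefore deform the family in these neighbourhoods until $h_a=\frac12(1+|y|^2)$ for $|z|\le1$. By Lemma~\ref{lemma.collar} we can also make all $h_a$ agree near $\partial_+W$. Now deform linearly, for $|z|\le1$, to
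\[
1-\tfrac12w(z)(1-|y|^2).
\]
Here $w=1$ near $z=\pm1$, $w(0)=\eta>0$, and $zw'(z)>0$ whenever $z\ne0$ and $w(z)\ne1$.

For small $\eta$, the set $\{h_a\ge1-\eta\}$ is a regular neighbourhood of $\partial_+W$ and the discs. It is independent of $a$, and all $h_a$ agree near it. The set $W'=\{h_a\le1-\eta\}$ is $W$ cut along $\sigma$. By induction and Case 1, the family $h_a|_{W'}$ can be contracted through functions that are admissible on each component, up to the factor $1-\eta$. By Lemma~\ref{lemma.collar} the contraction can be taken constant near $\partial_+W'$. It then extends to a contraction in $\calF_\sigma$, proving the claim.

\begin{claim}\label{claim.section}
After a small perturbation of the family $f_a$, there are a triangulation of $\Sph^k$ and a simplicial map $v\mapsto D_v$ to $\calK$ such that $D_v$ is adapted to $f_a$ for all $a$ in the closed star of $v$.
\end{claim}

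We may assume that each $f_a$ has finitely many critical points. Fix a metric, and let $S_a$ be the set of points whose upward $\nabla f_a$-orbit does not reach $\partial_+W$. It is a compact union of finitely many orbits, and the flow deformation retracts $W\setminus S_a$ onto $\partial_+W$.

Let $\Delta$ be a closed disc in an interior regular level of $f_a$ with $\partial\Delta\cap S_a=\emptyset$. The \emph{cup} over $\Delta$ is the union of $\Delta$ and the upward orbits through $\partial\Delta$. It is a disc with a corner, and we call it essential if its boundary is not null-homotopic in $\partial_+W$. Bending $\Delta$ slightly downwards and rounding the corner gives an adapted disc with the same boundary, arbitrarily close to the cup. A cup extends to a continuous family of cups for nearby $a$. Such a family has disjoint parallel copies, obtained by flowing $\Delta$ up a little and shrinking it.

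\emph{Given finitely many essential cups for $f_a$, possibly none, there is an essential cup disjoint from all of them.} To see this, note first that the kernel of $\pi_1(W\setminus S_a)\to\pi_1(W)$ is nontrivial. By general position it is normally generated by meridians of the nonconstant orbits in $S_a$. So essential cups exist. Now take the highest of the given base discs, and flow it up slightly to a disc $\Delta$. Take tiny disjoint discs in $\Delta$ around the finitely many points of $\Delta\cap S_a$. Above their bases, the given cups are unions of orbits that miss $S_a$. Hence the cups over the tiny discs are disjoint from the given ones. Their boundaries, together with that of the cup over $\Delta$, bound a planar surface in $\partial_+W$. So one of them is essential.

We globalise by descending through skeleta, in the manner of~\cite[Section~6]{GRW}. Put $Y_k=\Sph^k$. Suppose that we have a compact polyhedron $Y_j\subset\Sph^k$ of dimension $j$, and finitely many families of essential cups over compact subsets of $\Sph^k$. Each point of $Y_j$ has a compact neighbourhood that carries a family of essential cups disjoint from all earlier ones, wherever both are defined. Triangulate $Y_j$ so that each $j$-simplex $\tau$ lies in the interior of such a neighbourhood, and call the corresponding family $E_\tau(a)$. Let $Y_{j-1}$ be the $(j-1)$-skeleton, and continue down to $j=0$.

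At the end, restrict the families of each dimension to pairwise disjoint open neighbourhoods of their open simplices. These neighbourhoods cover $\Sph^k$. Shrink them to compact sets $Q_\tau$ whose interiors still cover. Choose $k+1$ parallel copies $E_{\tau,0},\dots,E_{\tau,k}$ of each family, close to the original. Then there is $\eta>0$ such that, for each $a$, all the cups $E_{\tau,i}(a)$ with $a\in Q_\tau$ are more than $2\eta$ apart.

Every point of $\Sph^k$ has a neighbourhood $O$, contained in some $Q_\tau$, and \emph{fixed} essential discs $D_{O,0},\dots,D_{O,k}$ with the following property: for all $a\in O$, the disc $D_{O,i}$ is adapted to $f_a$ and lies within distance $\eta$ of $E_{\tau,i}(a)$. Take the barycentric subdivision of a triangulation so fine that the closed star of each vertex $v$ lies in one such set $O(v)$. If $v$ is the barycentre of an $i$-simplex, put $D_v=D_{O(v),i}$. Adjacent vertices have different $i$, so their discs are disjoint. This proves the claim.

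By Claim~\ref{claim.K}, the map of Claim~\ref{claim.section} extends to a simplicial map $\sigma$ on a triangulation of $D^{k+1}$ extending that of $\Sph^k$. To a simplex $\tau_0\subset\dots\subset\tau_j$ of the barycentric subdivision, assign the space $\calF_{\sigma(\tau_0)}$. Its faces are assigned subspaces of this space, and $a\mapsto f_a$ maps each simplex in $\Sph^k$ into the space assigned to it. By Claim~\ref{claim.sigma}, we can extend the family over $D^{k+1}$ simplex by simplex, keeping this property.

\begin{case}
$\partial_-W$ contains spheres.
\end{case}

We may assume that all $f_a$ agree near $\partial_-W$. Cap each sphere with a ball $\{|x|\le1\}$ on which we extend $f_a$ smoothly by $|x|^2-1$. This gives a family in $\calF'(\widehat W)$, for a compression body $\widehat W$ covered by the previous cases. It therefore extends to a family $f_a$, $a\in D^{k+1}$. Let $g_a$ and $u_a$ be given by Lemma~\ref{lemma.negative}.

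If $d$ is the $g_a$-distance from the centre of a cap, then
\[
\tr_P\nabla^2\log d=2d^{-2}|\nabla^\perp d|^2+O(1)
\]
is bounded below. Let $\psi_a$ be the sum of these logarithms, each multiplied by a cutoff supported near its centre. For small $\eps$ and $0\le t\le1$, the function $u_a+t\eps\psi_a$ is $2$-convex away from the centres.

Let $W_r\cong W$ be $\widehat W$ with the balls $\{|x|<r\}$ removed. For small $r$, the radial derivative of $u_a+t\eps\psi_a$ on $\{|x|=r\}$ is positive if $t=1$, and it is positive for all $t$ if $a\in\Sph^k$. Hence the family $f_a|_{W_r}$, $a\in\Sph^k$, is null-homotopic in $\calF'(W_r)$. Letting $r$ increase to $1$ deforms it to the original family.
\end{proof}

\section{Proofs of the main results}\label{sec.proofs}

\begin{proof}[Proof of Theorem \ref{theo.main}]
By Lemma~\ref{lemma.largest} and Proposition~\ref{prop.functions}, only the weak equivalence remains to be shown. Let $K_s$, $s\in D^k$, $k\ge0$, be a family in $\calH_C$ with $K_s\in\calD_C$ for $s\in\partial D^k$. We have to deform it into $\calD_C$ while keeping the boundary family in $\calD_C$. As both spaces are open in the space of all domains, we may assume that the family is smooth.

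Choose $N=N_j$ in the interior of all $K_s$, with $j$ so large that Proposition~\ref{prop.functions} gives $2$-convex functions $f_s$ for $s\in\partial D^k$. By isotopy extension, we identify all $K_s\setminus\Int N$ with one disjoint union $W$ of compression bodies, carrying metrics $g_s$. We treat its components separately. By Theorem~\ref{thm.functions}, the $f_s$ extend to admissible functions for all $s\in D^k$. After a small perturbation the family is smooth and each member has finitely many critical points. Theorem~\ref{thm.family} now gives full shrinkable blocks $L_s$, and hence mean convex domains $K_s'=N\cup L_s$.

Since $L_s$ is full, the flow of $-\nabla f_s/|\nabla f_s|^2$ carries each point of $\partial K_s$ to $\partial L_s$. Following each orbit for the fraction $t\in[0,1]$ of its travel time deforms $K_s$ to $K_s'$ within $\calH_C$. For $s\in\partial D^k$ the intermediate boundaries are level sets of $f_s$, so this deformation stays in $\calD_C$.

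It remains to check that $C(K_s')=C$. Paths of blocks can be approximated by smooth ones, and $L_s$ is shrinkable. So local constancy gives $C(K_s')\subset N\cup\Sk(L_s)$. Outside $N$ this set is a finite union of curves and points. Hence $C(K_s')\subset N$, and therefore $C(K_s')=C(N)=C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.sphere}]
The space of embeddings $\bar B^3\to M$ is homotopy equivalent to the orthonormal frame bundle, and $\Diff(\bar B^3)\simeq O(3)$ by~\cite{Ha83}. So the space of all balls in $M$ is weakly equivalent to $M$. For the first assertion, by Theorem~\ref{theo.main}, it suffices to show that every mean convex sphere bounds some $K\in\calD$ with $C(K)=\emptyset$. If $M$ is complete with $\Ric_g\ge0$, such a domain $K$ exists by~\cite[Proposition~2.1]{BM}, and $C(K)=\emptyset$ by Lemma~\ref{lemma.which}.

Let $M$ be closed, without stable minimal spheres or projective planes. Meeks--Yau~\cite{MY} showed that, if $\pi_2(M)\ne0$, there is a homotopically nontrivial sphere of least area, and that it is embedded or doubly covers an embedded projective plane. Hence $\pi_2(M)=0$. Every mean convex sphere therefore separates and bounds some $K\in\calD$. The negative boundary of a compression body with spherical positive boundary consists of spheres. So $\partial C(K)$ consists of stable minimal spheres and projective planes, and must be empty.

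Finally, let $g$ be bumpy and let $S$ be a stable minimal sphere or projective plane. By Lemma~\ref{lemma.which}, $S$ is a trapped region, so it has a mean convex regular neighbourhood. A boundary component of this neighbourhood is a mean convex sphere. It is either nonseparating or bounds a mean convex domain containing $S$. In neither case can it be joined to a small geodesic sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.lens}]
We identify $\calM_{H>0}(p,q)$ with the space of mean convex Heegaard solid tori $K$. Let $N$ be a thin regular neighbourhood of $C=C(K)$. Then $K\setminus\Int N$ is a connected compression body whose positive boundary is a torus, so $\partial N$ consists of spheres and at most one torus. Each sphere bounds a ball in $K$, and this ball must be a component of $N$. If there is a torus, filling in the balls turns the compression body into a product, so the torus is parallel to $\partial K$. Neither a ball nor a solid torus is a regular neighbourhood of a closed surface. Thus $C$ has one of the two types in the statement. By Theorem~\ref{theo.main}, it remains to count the components of $\calH_C$ that consist of Heegaard solid tori, for each trapped region $C$ of these types.

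Suppose that $C$ consists of $n$ balls. We must count the components of the space of Heegaard solid tori with $C$ in their interior. This space is a fibre of the fibration
\[
\{(K,B_1,\dots,B_n)\}\longrightarrow\{(B_1,\dots,B_n)\},
\]
where the $B_i$ are disjoint balls, lying in the interior of the Heegaard solid torus $K$ on the left and in $M$ on the right. The base is connected, with fundamental group $\pi_1(M)^n$. Since $\pi_1(K)\to\pi_1(M)$ is onto, every component of the total space maps onto this group. So the fibre has as many components as the total space, that is, one for each isotopy class of Heegaard solid tori. There are $e(p,q)$ such classes. Indeed, the Heegaard torus is unique up to isotopy, and its sides can be exchanged exactly when $q\equiv\pm1\pmod p$; see \cite[Th\'eor\`eme~1 and Lemme~4]{Bo} and \cite[Section~6]{BO}.

Suppose that $C$ consists of a Heegaard solid torus $V$ and $n$ balls. Now $K$ ranges over the regular neighbourhoods of $V$ that contain the balls in their interior. The space of all regular neighbourhoods of $V$ is connected, and $\pi_1(K\setminus V)\to\pi_1(M\setminus V)$ is onto. The same argument, with balls in $M\setminus V$, gives exactly one component.
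\end{proof}

For the last two theorems we need the local structure of the condition $H\ge0$. Let $\calY$ be the space of co-oriented surfaces in $\calS$ with $H\ge0$ that are not stable minimal surfaces.

\begin{lemma}\label{lemma.local}
\begin{enumerate}
\item $\calY$ is a topological Fr\'echet manifold with boundary, and its interior is $\calS_{H>0}$.
\item Every stable $\Sigma\in\calZ$ has an open neighbourhood in $\calS_{H\ge0}$ that deformation retracts onto an open arc of surfaces foliating a neighbourhood of $\Sigma$. No other surface passes through $\Sigma$ during the deformation.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H(u)$ be the mean curvature of the normal graph of $u$ over a co-oriented surface $\Sigma$. Its linearisation at $u=0$ is the operator $J$ from Lemma~\ref{lemma.which}.

Let $\Sigma\in\calY$ be such that $H$ has zeros. There is a function $\varphi$ with $J\varphi>0$ on $\{H=0\}$. If $\Sigma$ is minimal, it is unstable, and we take a negative first eigenfunction. Otherwise we take $\varphi=-e^{\Lambda w}$, where $w$ has no critical points on the proper closed subset $\{H=0\}$ and $\Lambda$ is large. Write $u=v+t\varphi$, with $v$ in a closed complement of $\RR\varphi$. Near $u=0$, the continuous function $\min H(v+t\varphi)$ is strictly increasing in $t$. Its zero set is therefore a continuous graph $t=t(v)$, and $(v,t-t(v))$ is the required boundary chart.

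Now let $\Sigma$ be minimal and stable, with first eigenfunction $\varphi>0$ and $\int\varphi^2=1$. Write
\[
H(u)=(w+h)\varphi,\qquad\int w\varphi^2=0,\quad h\in\RR,\qquad t=\int u\varphi .
\]
Since $J$ is invertible on $\varphi^\perp$, the inverse function theorem in H\"older spaces and elliptic regularity show that $(w,t)$ are coordinates near $\Sigma$. We use a neighbourhood $\{\|w\|_{C^{2,\alpha}}<\eps,\ |t|<\eps\}$, on which $h=h(w,t)$. The arc $w=0$ is a foliation near $\Sigma$ and lies in $\calS_{H\ge0}$.

Let $J_u$ be the linearisation of $H$ at $u$, and let $\psi$ solve $J_u^*\psi\in\RR\varphi$ with $\int\psi\varphi=1$. Then $\psi=\varphi$ for $u=0$, so $|\psi-\varphi|\le\varphi/4$ for small $\eps$. A variation with $\dot t=0$ satisfies $\int\psi J_u\dot u=0$, that is, $\dot h=-\int(\psi-\varphi)\varphi\,\dot w$. Hence
\[
\Bigl|\frac{d}{d\sigma}h(\sigma w,t)\Bigr|\le\frac14\int|w|\varphi^2\le\frac12\min\{-\min w,\ \max w\}.
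\]
So if $w\ne0$, then as $\sigma$ decreases from $1$ to $0$, the minimum of $\sigma w+h(\sigma w,t)$ strictly increases and its maximum strictly decreases. The deformation $(w,t)\mapsto(\sigma w,t)$ therefore preserves both $H\ge0$ and $H\le0$, and makes them strict at once when $w\neq0$. This proves the second point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.weak}]
Write $\calZ=\calZ_s\sqcup\calZ_u$ for the stable and the unstable surfaces. Both sets are open and closed in $\calZ$. Forgetting the co-orientation is a closed surjection $\calY\to\calS_{H\ge0}\setminus\calZ_s$ that is injective outside $\widetilde\calZ_u$. So $\calS_{H\ge0}\setminus\calZ_s$ is the pushout of $\calZ_u\leftarrow\widetilde\calZ_u\hookrightarrow\calY$.

We use standard facts on absolute neighbourhood retracts (ANRs) from~\cite{Hu}. The metrisable manifold $\calY$ is an ANR. By Lyapunov--Schmidt reduction, $\widetilde\calZ_u$ is locally a subset of a Euclidean space; being locally contractible, it is also an ANR. The closed inclusion $\widetilde\calZ_u\hookrightarrow\calY$ is thus a cofibration, and the pushout is a homotopy pushout. The boundary of $\calY$ has a collar by Brown's theorem~\cite{Br}, so $\calS_{H>0}\hookrightarrow\calY$ is a homotopy equivalence. The inclusion of $\widetilde\calZ_u$ is homotopic in $\calY$ to the small push along the first eigenfunction, which lands in $\calS_{H>0}$. This identifies $\calS_{H\ge0}\setminus\calZ_s$ with the double mapping cylinder for $\calZ_u$.

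The set $\calZ_s$ is closed and discrete. Take disjoint neighbourhoods of its points as in Lemma~\ref{lemma.local}. Each is contractible. With its centre removed, it deformation retracts onto two half-arcs, which lie in $\calS_{H>0}$ because the centre is isolated in $\calZ$. Adding these neighbourhoods therefore attaches one edge for each point of $\calZ_s$, up to weak equivalence. Finally, for a bumpy metric $\calZ$ is discrete by the inverse function theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.nonneg}]
By Lemma~\ref{lemma.local}, a Heegaard solid torus with $H\ge0$ and $H\not\equiv0$ can be deformed to a mean convex one while keeping $H\ge0$. We claim that the same holds for a Heegaard solid torus $V$ with minimal boundary $\Sigma$.

Let $\Sigma_t\subset V$, $0\le t<T$, be the maximal family of smooth embedded equidistant surfaces. With respect to the normal pointing back towards $\Sigma$, they satisfy $\partial_tH=|A|^2+\Ric_g(\nu,\nu)\ge0$. So $H\ge0$ on all of them, and we are done unless they are all minimal. In that case they are totally geodesic, and they sweep out a Riemannian product $\Sigma\times[0,T)$. There are then no focal points at time $T$, so $\Sigma_T$ is an immersed totally geodesic surface that touches itself. It therefore doubly covers an embedded one-sided surface. This is impossible, because $V$ embeds in $\RR^3$. The claim follows.

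Thus every element of $\calM_{H\ge0}(p,q)$ is joined to $\calM_{H>0}(p,q)$. By Theorem~\ref{theo.main} and Lemma~\ref{lemma.which}, the components of the latter space correspond to the $e(p,q)$ isotopy classes of Heegaard solid tori. If $e(p,q)=1$, the proof is complete. Otherwise $p\ge5$, and we conclude as in~\cite{BM} by passing through a minimal torus. Ketover--Liokumovich--Song~\cite{KLS} proved that every metric on a lens space with $p\ge3$ admits a minimal Heegaard torus. Its two sides represent the two isotopy classes. By the claim, it is joined to both components of $\calM_{H>0}(p,q)$.
\end{proof}

\end{document}
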